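\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{MainTheorem}{Theorem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
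\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Non-uniruledness of Hilbert modular varieties]
{Non-uniruledness of Hilbert modular varieties \\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hilbert modular varieties of a totally real field of large root discriminant are not covered by rational or elliptic curves modulo any prime not dividing the discriminant. In particular, they are not unirational, even inseparably. Away from characteristics $2$ and $3$, the generalized Riemann hypothesis leaves only finitely many exceptional fields, all degrees taken together.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a totally real field of degree $n\geq 2$ and discriminant $D$, let $\fc$ be a fractional ideal of $F$, and let $k$ be an algebraically closed field whose characteristic $p\geq 0$ does not divide $D$. We write $M(\fc)_k$ for the Hilbert modular variety over $k$ without level structure, that is, the coarse moduli space of $\fc$-polarized abelian varieties with real multiplication by the integers of $F$ (see \S\ref{subsec:moduli}).

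For $p=0$, these varieties are of general type with finitely many exceptions, by Hirzebruch--Zagier \cite{HZ} and Tsuyumine \cite{Ts}, and so are not uniruled. In each fixed dimension, Rousseau--Touzet \cite{RT} proved the Green--Griffiths--Lang conjecture for all but finitely many of them. For $p>0$, pluricanonical forms exclude only separable rulings, and a surface of general type can be unirational (Shioda \cite{Shio}). Our aim is to exclude the inseparable rulings as well, at all primes $p\nmid D$ at once and uniformly in the dimension.

\begin{MainTheorem}[cf. Theorem~\ref{thm:main}]
There are an absolute constant $\delta_0$ and a finite set $\mathcal E$ of totally real fields such that $M(\fc)_k$ is not covered by curves of genus at most one in each of the following cases:
\begin{enumerate}
\item[(a)] $D^{1/n}\geq\delta_0$.
\item[(b)] $p\neq 2,3$, $F\notin\mathcal E$, and the narrow class group of $F$ has $2$-rank at most $n/6$.
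\end{enumerate}
In particular, $M(\fc)_k$ is then neither uniruled nor unirational. If the generalized Riemann hypothesis holds for Dedekind zeta functions, the condition on the $2$-rank can be omitted from \textup{(b)}.
\end{MainTheorem}

By (a), only finitely many fields of a given degree are exceptional, and they can be listed independently of $p$. The primes dividing $D$ are not treated here.

The usual obstruction to inseparable uniruledness is a Frobenius eigenvalue not divisible by $p$. Sawin \cite{Sa} applied it to $\overline{M}_{1,n}$. In our case it would require a suitable Hilbert eigenform for every single $p$. Church \cite{Chu} uses symmetric differentials instead, for certain product-quotient surfaces, and our obstruction is of this second kind. The hyperbolicity theorems of Alexandre \cite{Al} and Baudin--Patakfalvi--Zhang \cite{BPZ} in positive characteristic concern logarithmic pairs and smooth complete families. They do not control curves passing through the cusps and the elliptic points.

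The proof runs as follows. The cotangent bundle of a Hilbert modular variety is a sum of $n$ line bundles, so a modular form of parallel weight $2m$ is a symmetric differential of degree $nm$. If it vanishes enough at the cusps and the elliptic points, it vanishes along every curve of genus at most one. We find such a form by counting conditions, in the manner of \cite{Ts} and \cite{RT}, after comparing the elliptic points in characteristic $p$ with those over $\CC$. A curve of genus at most one then either lies in the divisor of the form or has a vanishing Kodaira--Spencer component. In the second case we show that, unless it lies in the non-ordinary locus, it is the image under a partial Frobenius morphism of a curve of smaller degree. This is a variant of Szpiro's Frobenius descent \cite{Sz}, and after boundedly many steps we reach the first case. Part (b) comes from keeping track of the constant in the count. It is $2\pi^2e=53.65\ldots$, which is smaller than Odlyzko's asymptotic lower bound $60.8\ldots$ for the root discriminant.

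\section{Notations and conventions}

\subsection{}\label{subsec:field}
We denote by $\OO$, $\fd$, $h$, $\Reg$ and $\Cl^+$ the ring of integers, the different, the class number, the regulator and the narrow class group of $F$. The absolute norm is written $\Nm$. Let $U$ be the group of units and $U^+$ the subgroup of totally positive units, so that $|\Cl^+|=h\,[U^+:U^2]$. For a real number $s$ with $1<s\leq 2$, we set
\[
\mu=[\Cl^+:(\Cl^+)^2],\qquad Z=Z(s)=\zeta_F(s)\,(4^n\sqrt D)^{s-1}.
\]
Let $\epsilon=1$ if $p\in\{2,3\}$, and $\epsilon=0$ otherwise. The letter $e$ always stands for $2.718\ldots$. We shall work under the condition that, for some $s$,
\begin{equation}\tag{$*$}\label{eq:star}
D>(2\pi^2e)^n\,Z\,\bigl(\mu+512\,n^5+32\,\epsilon\,n^2\,22^n\bigr).
\end{equation}
It is verified in Appendix~\ref{app}.

\subsection{}\label{subsec:covered}
A variety $Y$ over $k$ is {\em covered by curves of genus at most one} if there are a smooth projective family $\mathcal B\to T$ of connected curves of genus $0$ or $1$ over a variety $T$, and a dominant rational map $\mathcal B\dashrightarrow Y$ which is non-constant on the general fiber. No separability is required. Uniruled and unirational varieties of positive dimension have this property.

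If $Y$ is defined over an algebraically closed subfield of $k$, such a family can be spread out and specialized to that subfield. So we assume from now on that $k=\overline{\FF}_p$ or $k=\CC$. Put $R=W(k)$ in the first case and $R=\CC$ in the second. We embed an algebraic closure of the fraction field of $R$ in $\CC$. This identifies the $n$ homomorphisms $\tau:\OO\to k$ with the real embeddings of $F$, and the roots of unity of $k$ with complex roots of unity.

\subsection{}\label{subsec:moduli}
The facts recalled in \S\S\ref{subsec:moduli}--\ref{subsec:cusps} are found in \cite{Ra}, \cite{Cha} and \cite[Chapter~I]{KaCM}.

An {\em HBAV} is an abelian scheme $A$ of relative dimension $n$ with an action of $\OO$, whose Lie algebra is locally free of rank one over $\OO$ tensored with the structure sheaf. A {\em $\fc$-polarization} is an isomorphism from $\fc$ onto the module of symmetric $\OO$-linear homomorphisms $A\to A^\vee$, under which the totally positive elements correspond to the polarizations. We write $\dagger$ for the Rosati involution. An $\OO$-linear endomorphism $\beta$ with $\beta^\dagger=\beta$ acts on this invertible module, so $\beta\in\OO$. Automorphisms are required to respect $\OO$ and the polarization.

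Fix an integer $N\geq 3$ invertible in $k$. Let $X$ be a connected component of the moduli scheme over $R$ of $\fc$-polarized HBAV's with full level $N$ structure. It is smooth and quasi-projective of relative dimension $n$, with geometrically irreducible fibers. The group $G\simeq SL_2(\OO/N)/\{\pm1\}$ acts on $X$. The stabilizer of a geometric point $A$ is $\Aut(A)/\{\pm1\}$, and $M(\fc)_k=X_k/G$.

Let $\omega=\bigoplus_\tau\omega_\tau$ be the Hodge bundle. A power of $\det\omega$ descends to an ample line bundle on the minimal compactification of $M(\fc)_k$. On a complete curve carrying a semi-abelian family, this line bundle pulls back to the same power of the Hodge determinant.

\subsection{}\label{subsec:forms}
The Kodaira--Spencer isomorphism gives a $G$-stable decomposition $\Omega_{X/R}=\bigoplus_\tau L_\tau$ with $L_\tau\simeq\omega_\tau^{\otimes2}$. We set
\[
L=\bigotimes_\tau L_\tau\subset\operatorname{Sym}^n\Omega_{X/R},\qquad
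V_m(k)=H^0(X_k,L^{\otimes m})^G.
\]
Thus $V_m(\CC)$ is the space of Hilbert modular forms of level one and parallel weight $2m$. By Siegel's volume formula and Shimizu's dimension formula \cite{Shim},
\[
\dim V_m(\CC)=\frac{2\,\zeta_F(2)\,D^{3/2}}{(2\pi^2)^n}\,m^n+o(m^n).
\]

\subsection{}\label{subsec:cusps}
There are $h$ cusps, one for each ideal class $[\fb]$, and the lattice of exponents at $[\fb]$ is $S=\fc\fb^2$. There, an element $f\in V_m(k)$ has an expansion $\sum c_\nu q^\nu$, where $\nu\in S$ is zero or totally positive, and $c_{u^2\nu}=c_\nu$ for $u\in U$.

Let $x\in X(k((w)))$ be a point which does not extend to $k[[w]]$. Then the underlying polarized HBAV is, for one of the cusps, the Tate variety of a homomorphism $S\to k((w))^\times$, $\nu\mapsto q^\nu$. We have $\ord q^\nu=\Tr(\xi\nu)$ for a totally positive $\xi\in F$. The homomorphism is unique up to the substitutions $\nu\mapsto u^2\nu$ $(u\in U)$. Moreover,
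\[
x^*f=\Bigl(\sum c_\nu q^\nu\Bigr)\Bigl(\prod_\tau\ell_\tau\Bigr)^m,
\]
where $\ell_\tau$ is a basis of $x^*L_\tau$ whose image in $k((w))\,dw$ is a $k$-linear combination of the forms $dq^\nu/q^\nu$.

\section{Comparison of elliptic points}

An {\em elliptic pair} is a pair $(x,\gamma)$ with $x\in X(k)$, $1\neq\gamma\in G$ and $\gamma x=x$. It is {\em tame} if the order of $\gamma$ is invertible in $k$, and {\em wild} otherwise. This section is devoted to the following estimate.

\begin{Theorem}\label{thm:elliptic}
\begin{enumerate}
\item[(1)] For a tame pair $(x,\gamma)$, the map $\gamma^*$ acts on the fiber of $L_\tau$ at $x$ by $\exp(2\pi ia_\tau)$ with $0<a_\tau<1$. Summing over the $G$-orbits of tame pairs, we have
\[
\sum_{(x,\gamma)}\ \prod_\tau\frac{e^{-a_\tau}}{a_\tau}\leq 512\,n^5\sqrt D\,Z.
\]
\item[(2)] For a wild pair $(x,\gamma)$, we have $p\in\{2,3\}$ and $\gamma$ has order $p$. The ideal of the fixed scheme of $\gamma$ in $X_k$ contains the squares of the members of a regular system of parameters at $x$. There are at most $32\,n^2\sqrt D\,Z$ orbits of wild pairs.
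\end{enumerate}
\end{Theorem}

We prepare three lemmas. Let $A$ be the HBAV at $x$, let $\alpha\in\Aut(A)$ represent $\gamma$, and let $r$ be the order of $\gamma$. Since $\alpha^\dagger=\alpha^{-1}$, the element $t=\alpha+\alpha^{-1}$ lies in $\OO$. As $\alpha\neq\pm1$ has finite order, $t=\zeta+\zeta^{-1}$ for a root of unity $\zeta$ such that $\zeta^2$ has order $r$. Thus $K=F[\alpha]\simeq F(\zeta)$ is a CM quadratic extension of $F$.

\begin{Lemma}\label{lem:deform}
Assume $p>0$. If $p\mid r$, then either $p=r=2$ and $t=0$, or $p=r=3$ and $t=\pm1$. In all cases, the completed local ring at $x$ of the fixed scheme of $\gamma$ in $X$ is a completed local ring of
\[
P=R[y_\tau]_\tau\big/\bigl(y_\tau^2-\tau(t)y_\tau+1\bigr)_\tau .
\]
\end{Lemma}

\begin{proof}
The maximal real subfield of $\QQ(\zeta)=\QQ(\zeta_{2r})$ lies in $F$, so it is unramified at $p$. Hence the inertia group at $p$ in $(\ZZ/2r)^\times$ is contained in $\{\pm1\}$. If $p\mid r$, this forces $r=p\leq3$, and the first assertion follows.

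Let $H=\bigoplus H_\tau$ be the first crystalline cohomology. Each $H_\tau$ has rank two, and $\alpha$ has determinant one on it because it preserves the polarization. We claim that $\alpha$ is not a scalar on $H(k)_\tau$. Such a scalar would be $\pm1$, which is not a root of $Q_\tau=T^2-\tau(t)T+1$ in $k$ if $p\nmid r$. If $p\mid r$, then $R[T]/(Q_\tau)$ is a discrete valuation ring, so $H(R)_\tau$ is free of rank one over it. This proves the claim.

Now let $S'\to S$ be a square-zero extension of Artin local $R$-algebras with residue field $k$, and consider a deformation of $(A,\alpha)$ over $S$. By Grothendieck--Messing theory \cite{Me}, its liftings to $S'$ correspond to the liftings of the lines $\omega_\tau\subset H(S)_\tau$ to $\alpha$-stable direct summands of $H(S')_\tau$. The polarization imposes no condition, since a line is isotropic. By the claim and Nakayama's lemma, $H(S')_\tau\simeq S'[T]/(Q_\tau)$. For each root $y\in S'$ of $Q_\tau$, this module has exactly one direct summand of rank one on which $T$ acts as $y$, namely the one generated by $T-(\tau(t)-y)$. Therefore, taking the eigenvalues of $\alpha$ on the $\omega_\tau$ gives a formally \'etale morphism from the deformation space of $(A,\alpha)$ to $\operatorname{Spec}P$. That deformation space is the completion of the fixed scheme.
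\end{proof}

Define $b_\tau\in(0,1)$ by $\tau(t)=2\cos\pi b_\tau$. Over $\CC$, the automorphism $\alpha$ acts on $\omega_\tau$ by $\exp(\pm\pi ib_\tau)$. We call the collection of these $n$ signs the {\em type} of $(A,\alpha)$. The next lemma makes the classical count of elliptic points by class numbers (cf.\ \cite{Shim}) uniform in $F$ and $t$.

\begin{Lemma}\label{lem:count}
The number of isomorphism classes of pairs $(A,\alpha)$ over $\CC$ with given $t$ and given type is at most
\[
32\,n^2\sqrt D\,Z\prod_\tau\frac{\sin\pi b_\tau}{\pi}.
\]
\end{Lemma}

\begin{proof}
Let $\chi$ and $\Delta$ be the quadratic character and the relative discriminant of $K/F$. Let $\ff$ be the conductor of $\OO[\alpha]$, so that $\Delta\ff^2=(4-t^2)$.

The lattice $H_1(A,\ZZ)$ is an invertible ideal $I$ of an order $\Lambda\supset\OO[\alpha]$, whose conductor $\ff'$ divides $\ff$. The polarization is given by a form $\Tr_{K/F}(\lambda x\bar y)$, where $\lambda$ is totally imaginary with signs prescribed by the type. Its values on $I$ must generate a prescribed ideal. So $\Nm_{K/F}I$ lies in a prescribed narrow class, and $I$ determines $\lambda$ up to $U^+$. Multiplying $\lambda$ by an element of $U^2$ does not change the isomorphism class. By class field theory, the image of the norm $\Pic(\Lambda)\to\Cl^+$ has index at most two. Hence $\Lambda$ contributes at most
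\[
[U^+:U^2]\cdot\frac{2\,|\Pic(\Lambda)|}{|\Cl^+|}=\frac{2\,|\Pic(\Lambda)|}{h}
\]
classes.

Let $w_K$ be the number of roots of unity in $K$. The class number formulas for orders and for CM fields give
\begin{gather*}
|\Pic(\Lambda)|\leq h_K\Nm\ff'\prod_{\fp\mid\ff'}\Bigl(1-\frac{\chi(\fp)}{\Nm\fp}\Bigr),\\
\frac{h_K}{h}\leq\frac{2\,w_K\sqrt{D\Nm\Delta}}{(2\pi)^n}\,L(1,\chi).
\end{gather*}
Put $E_\fp(s)=(1-\chi(\fp)\Nm\fp^{-s})/(1-\Nm\fp^{-s})$. Summing a geometric series at each prime, and using $E_\fp(1)\geq1$, we get
\[
\sum_{\ff'\mid\ff}\Nm\ff'\prod_{\fp\mid\ff'}\Bigl(1-\frac{\chi(\fp)}{\Nm\fp}\Bigr)\leq\Nm\ff\prod_{\fp\mid\ff}E_\fp(1).
\]
Moreover, $\sqrt{\Nm\Delta}\,\Nm\ff=\prod_\tau2\sin\pi b_\tau$. So the number of pairs is at most
\[
4\,w_K\sqrt D\cdot L(1,\chi)\prod_{\fp\mid\ff}E_\fp(1)\cdot\prod_\tau\frac{\sin\pi b_\tau}{\pi}.
\]
Since $\varphi(w_K)\leq2n$, we have $w_K\leq2\varphi(w_K)^2\leq8n^2$. On $[1,\infty)$ we have $|E_\fp'/E_\fp|\leq2\log\Nm\fp$, so $E_\fp(1)\leq\Nm\fp^{2(s-1)}E_\fp(s)$. Together with Lemma~\ref{lem:L}, this yields
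\[
L(1,\chi)\prod_{\fp\mid\ff}E_\fp(1)\leq
\bigl(\sqrt{D\Nm\Delta}\,\Nm\ff^2\bigr)^{s-1}L(s,\chi)\prod_{\fp\mid\ff}E_\fp(s)\leq Z.
\]
The last inequality follows from $\Nm(4-t^2)\leq4^n$ and a comparison of Euler factors with those of $\zeta_F(s)$.
\end{proof}

\begin{Lemma}\label{lem:sine}
For $0<b<1$,
\[
\frac{\sin\pi b}{\pi}\Bigl(\frac{e^{-b}}{b}+\frac{e^{-(1-b)}}{1-b}\Bigr)\leq1.
\]
\end{Lemma}

\begin{proof}
Put $y=b(1-b)$. Both $b$ and $1-b$ are at least $y$, so the sum in parentheses is at most $e^{-y}/y$. By the product formula for the sine,
\[
\frac{\sin\pi b}{\pi y}=\prod_{j\geq1}\Bigl(1+\frac{y}{j(j+1)}\Bigr)\leq e^y.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elliptic}]
Suppose that $p>0$. The algebra $P$ is finite and flat over $R$. By Lemma~\ref{lem:deform}, every elliptic pair lifts to a finite extension of $R$, and hence gives an elliptic pair over $\CC$. Pairs in different $G$-orbits have lifts in different $G$-orbits. For a tame pair, the characters of $\gamma$ on the $L_\tau$ agree with those of its lift. Thus it is enough to count over $\CC$.

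(1) Over $\CC$, we have $a_\tau=b_\tau$ or $a_\tau=1-b_\tau$, according to the type. By Lemmas~\ref{lem:count} and~\ref{lem:sine}, the $2^n$ types with a given $t$ together contribute at most $32n^2\sqrt D\,Z$ to the sum. The root of unity $\zeta$ has degree at most $2n$ and order at most $8n^2$. So there are at most $16n^3$ values of $t$, and (1) follows.

(2) In the wild case, $P\otimes k\simeq k[z_1,\ldots,z_n]/(z_1^2,\ldots,z_n^2)$. This ring has embedding dimension $n$, so lifts of the $z_i$ form a regular system of parameters of $X_k$ at $x$. Replacing $\alpha$ by $-\alpha$ if necessary, we may assume that $t=0$ for $p=2$ and $t=1$ for $p=3$. It remains to sum the bound of Lemma~\ref{lem:count} over the $2^n$ types, and to note that $2<\pi$.
\end{proof}

\section{Nondegenerate curves of genus at most one}

By a {\em curve} in $M(\fc)_k$ we mean a non-constant rational map $\phi:B\dashrightarrow M(\fc)_k$ from a smooth connected projective curve. Its {\em genus} is that of $B$. By Theorem~\ref{thm:elliptic}, $G$ acts freely on $X_k$ outside a finite set. So $\phi$ lifts to an equivariant map $g:B'\dashrightarrow X_k$, where $B'\to B$ is a connected Galois covering whose group is a subgroup of $G$. Let
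\[
\theta_\tau:g^*L_\tau\longrightarrow\Omega_{B'}
\]
be the components of the differential of $g$. We call $\phi$ {\em nondegenerate} if no $\theta_\tau$ is identically zero. Our goal in this section is the following.

\begin{Theorem}\label{thm:nondeg}
Assume \eqref{eq:star}. Then there is a proper closed subset $Y(\fc)\subset M(\fc)_k$ which contains the image of every nondegenerate curve of genus at most one.
\end{Theorem}

Two lemmas are needed. The first compares the two characteristics through the invariants on a smooth Galois covering, a device used for the \'etale cohomology of $\overline{M}_{g,n}$ in \cite[\S2]{Mo}.

\begin{Lemma}\label{lem:dim}
$\dim_kV_m(k)\geq\dim_\CC V_m(\CC)$.
\end{Lemma}

\begin{proof}
We may assume that $p>0$. By the Koecher principle \cite{Ra}, the $R$-module $V=H^0(X,L^{\otimes m})^G$ is free of finite rank. By flat base change, its rank is $\dim V_m(\CC)$. If $f\in V$ vanishes on $X_k$, then $f/p$ is again an invariant section. Hence $V/pV$ injects into $V_m(k)$.
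\end{proof}

Let $S^\vee=S^{-1}\fd^{-1}$ be the dual of the lattice of exponents at a cusp. We call an exponent $\nu$ {\em small} if $\Tr(\xi\nu)\leq nm$ for some totally positive $\xi\in S^\vee$.

\begin{Lemma}\label{lem:cusps}
The number of $U^2$-orbits of small exponents, summed over all cusps, is at most $\mu\,e^n\sqrt D\,Z\,m^n+o(m^n)$.
\end{Lemma}

\begin{proof}
Let $\nu\neq0$ be small. The totally positive $\xi\in S^\vee$ minimizing $\Tr(\xi\nu)$ form a finite set. Choose an extreme point $\xi$ of its convex hull, and consider the integral ideal $\fn=\xi S\fd$.

We claim that $\Nm\fn\leq\sqrt D$. Otherwise $\Nm\xi$ exceeds the covolume $1/(\Nm S\sqrt D)$ of $S^\vee$. By Minkowski's theorem, there is then $0\neq\beta\in S^\vee$ with $|\tau(\beta)|<\tau(\xi)$ for all $\tau$. Both $\xi+\beta$ and $\xi-\beta$ are totally positive, so both attain the minimum. This contradicts the choice of $\xi$.

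For a fixed $\xi$, the exponents with $\Tr(\xi\nu)\leq nm$ are the lattice points of a simplex. Their number is
\[
\frac{(nm)^n}{n!\,\Nm\xi\,\Nm S\sqrt D}+o(m^n)\leq\frac{e^n\sqrt D}{\Nm\fn}\,m^n+o(m^n).
\]
A given ideal $\fn$ occurs at the cusp $[\fb]$ only if $\fb^2$ lies in the narrow class of $\fn\fc^{-1}\fd^{-1}$. This holds for at most $h/|(\Cl^+)^2|$ cusps. At each of them, $\fn$ comes from $[U^+:U^2]$ elements $\xi$ modulo $U^2$. So $\fn$ occurs at most $\mu$ times. Finally,
\[
\sum_{\Nm\fn\leq\sqrt D}\frac1{\Nm\fn}\leq\zeta_F(s)\,D^{(s-1)/2}\leq Z.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nondeg}]
We impose three kinds of linear conditions on $f\in V_m(k)$.

\begin{enumerate}
\item[(i)] At every cusp, $c_\nu=0$ for all small $\nu$.

\item[(ii)] For a tame pair $(x,\gamma)$, choose local bases $\ell_\tau$ of $L_\tau$ and regular parameters $z_\tau$ at $x$ such that $\gamma^*$ multiplies both $\ell_\tau$ and $z_\tau$ by $\exp(2\pi ia_\tau)$. Write $f=\bigl(\sum_jc_jz^j\bigr)\bigl(\prod\ell_\tau\bigr)^m$. We require
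\[
c_j=0\quad\text{whenever}\quad\sum_\tau(j_\tau+m)a_\tau\leq nm.
\]

\item[(iii)] For a wild pair $(x,\gamma)$, the order of $f$ at $x$ is greater than $22nm$.
\end{enumerate}

Since $f$ is invariant, it suffices to impose (ii) and (iii) at one pair in each $G$-orbit. Up to $o(m^n)$, the number of conditions for one tame pair is
\[
\frac{(n-\sum a_\tau)^n}{n!\prod a_\tau}\,m^n\leq e^nm^n\prod_\tau\frac{e^{-a_\tau}}{a_\tau}.
\]
For one wild pair it is $(22nm)^n/n!\leq22^ne^nm^n$. By Theorem~\ref{thm:elliptic} and Lemma~\ref{lem:cusps}, the total number of conditions is at most
\[
e^n\sqrt D\,Z\,\bigl(\mu+512\,n^5+32\,\epsilon\,n^2\,22^n\bigr)\,m^n+o(m^n).
\]
By \eqref{eq:star}, \S\ref{subsec:forms} and Lemma~\ref{lem:dim}, this is less than $\dim V_m(k)$ for large $m$. We fix such an $m$ and a non-zero $f$ satisfying (i)--(iii). Let $Y(\fc)$ be the image of its zero set.

Let $\phi$ be a nondegenerate curve whose image is not contained in $Y(\fc)$. We show that its genus is at least two. Regard $f$ as a symmetric differential of degree $nm$ and pull it back by $g$. The result $\eta'$ is non-zero because $g^*f$ and all the $\theta_\tau$ are non-zero. It is Galois invariant, so it descends to a rational section $\eta$ of $\Omega_B^{\otimes nm}$.

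Let $b'\in B'$ lie over $b\in B$. Denote its inertia group by $I$, put $r=|I|$, and let $d$ be the exponent of the different. Then
\[
r\ord_b\eta=\ord_{b'}\eta'-nmd.
\]
There are four cases.

\medskip
{\em Case 1: $g$ is not defined at $b'$.} We use the notation of \S\ref{subsec:cusps}. An element $\sigma\in I$ preserves the isomorphism class of the polarized HBAV, so $\sigma(q^\nu)=q^{u^2\nu}$ for some $u\in U$. Comparing orders, we find $u^2=1$. Hence all the $q^\nu$ lie in the completion of $k(B)$ at $b$. It follows that $\ord_bq^\nu=\Tr(\xi\nu)$ for a totally positive $\xi\in S^\vee$, and that each $dq^\nu/q^\nu$ has at most a simple pole at $b$. By (i), $\ord_b\sum c_\nu q^\nu>nm$. Thus $\ord_b\eta>0$.

\medskip
In the remaining cases, we set $x=g(b')\in X(k)$.

\medskip
{\em Case 2: $r=1$.} Here $\ord_b\eta\geq0$, and the inequality is strict if $f(x)=0$.

\medskip
{\em Case 3: $r>1$ and $r$ is invertible in $k$.} Choose a generator $\gamma$ of $I$ and a uniformizer $w$ at $b'$ with $\gamma^*w=\exp(2\pi i/r)\,w$. By equivariance, $\ord_{b'}g^*z_\tau$ (if finite) and $\ord_{b'}\theta_\tau(\ell_\tau)+1$ are positive integers congruent to $ra_\tau$ modulo $r$. So they are at least $ra_\tau$. By (ii),
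\[
\ord_{b'}\eta'\geq\min_{c_j\neq0}\ r\sum_\tau(j_\tau+m)a_\tau-nm>nm(r-1)=nmd.
\]
Thus $\ord_b\eta>0$.

\medskip
{\em Case 4: $p>0$ and $p\mid r$.} The action on $H(R)_\tau$, as in the proof of Lemma~\ref{lem:deform}, embeds $I$ in $PGL_2$ over a field of characteristic zero. So $I$ is cyclic, dihedral, $A_4$, $S_4$ or $A_5$. Its Sylow $p$-subgroup is normal. By Theorem~\ref{thm:elliptic}, we have $p\leq3$, and every element of order divisible by $p$ has order $p$. This leaves only $\ZZ/p$, $S_3$, $(\ZZ/2)^2$ and $A_4$, so $r\leq12$.

Let $v\geq1$ be the order at $b'$ of the pull-back of the maximal ideal $\fm_x$. For $1\neq\gamma\in I$, let $i(\gamma)$ be the minimum of $\ord_{b'}(\gamma^*y-y)$ over the functions $y$ regular at $b'$. Then $d=\sum_{\gamma\neq1}i(\gamma)$. If the order of $\gamma$ is prime to $p$, then $i(\gamma)=1$. Otherwise, take for $y$ the pull-backs of functions on $X_k$. We see that $i(\gamma)$ is at most the order of the pull-back of the ideal of the fixed scheme. By Theorem~\ref{thm:elliptic}(2), this gives $i(\gamma)\leq2v$. Hence $d\leq22v$. By (iii), $\ord_{b'}\eta'>22nmv\geq nmd$. Thus $\ord_b\eta>0$.

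\medskip
We have shown that $\eta$ is a non-zero regular pluricanonical form on $B$. It has a zero: either Case~1 occurs, or $g$ is a non-constant morphism $B'\to X_k$, in which case $g^*L$ has positive degree and $g^*f$ vanishes somewhere. Therefore $\deg\Omega_B>0$.
\end{proof}

\section{Descent along the partial Frobenius morphisms}

In this section, $k=\overline{\FF}_p$. For a prime $\fp\mid p$ of $F$, we write $\tau\mid\fp$ if $\fp$ is the kernel of $\tau:\OO\to k$. For an ordinary HBAV $A$, let $\Phi_\fp A$ be the quotient of $A$ by the $\fp$-part of the kernel of Frobenius. This defines the partial Frobenius morphism $\Phi_\fp$ from the ordinary locus of $M(\fc)_k$ to that of $M(\fc\fp)_k$. These morphisms commute, and their product over all $\fp\mid p$ is $A\mapsto A^{(p)}$. For a family $\mathbf a=(a_\fp)$ of non-negative integers, we put $\Phi^{\mathbf a}=\prod\Phi_\fp^{a_\fp}$ and $\fc_{\mathbf a}=\fc\prod\fp^{-a_\fp}$.

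Let $\phi$ be a curve. Because of the level structure, the HBAV on $B'$ extends to a semi-abelian scheme. Using its Hodge bundle, we set
\[
d_\fp(\phi)=\frac1{[B':B]}\sum_{\tau\mid\fp}\deg_{B'}\omega_\tau\in\frac1{|G|}\ZZ,\qquad
d(\phi)=\sum_{\fp\mid p}d_\fp(\phi).
\]
These numbers do not change if $B'$ is replaced by a finite covering. We call $\phi$ {\em ordinary} if its image meets the ordinary locus.

\begin{Theorem}\label{thm:descent}
Let $\phi:B\dashrightarrow M(\fc)_k$ be an ordinary curve. Then there are $\mathbf a$ and a nondegenerate ordinary curve $\phi_0:B\dashrightarrow M(\fc_{\mathbf a})_k$ such that $\phi=\Phi^{\mathbf a}\circ\phi_0$ and $p^{a_\fp}\leq|G|\,d(\phi)$ for all $\fp$.
\end{Theorem}

We divide the proof into four lemmas. Let $E$ be a separable closure of $k(B)$. Giving a curve $\phi$ amounts to giving a non-constant $\fc$-polarized HBAV $A$ over $E$ which is isomorphic to all of its conjugates over $k(B)$. Put $H=H^1_{dR}(A/E)=\bigoplus H_\tau$. Then $\theta_\tau$ is identified with the map
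\[
\omega_\tau\longrightarrow(H_\tau/\omega_\tau)\otimes\Omega_{E/k}
\]
induced by the Gauss--Manin connection. All curves in the lemmas are ordinary.

The first lemma is closely related to the result of Goren--de Shalit \cite{GS} that a tautological foliation on a Hilbert modular variety is $p$-closed only if its index set is stable under Frobenius.

\begin{Lemma}\label{lem:pcurv}
If $\theta_\tau=0$ for one $\tau\mid\fp$, then $\theta_\tau=0$ for all $\tau\mid\fp$.
\end{Lemma}

\begin{proof}
The Frobenius $\sigma$ of $k$ permutes the $\tau\mid\fp$ cyclically. So it suffices to show that $\theta_{\sigma\tau}=0$ implies $\theta_\tau=0$. There is an exact sequence of connections
\[
0\to(H_\tau/\omega_\tau)^{(p)}\xrightarrow{\ \mathsf F\ }H_{\sigma\tau}\xrightarrow{\ \mathsf V\ }\omega_\tau^{(p)}\to0,
\]
whose outer terms have $p$-curvature zero. By Katz \cite[Theorem~3.2]{KaP}, the $p$-curvature of $H_{\sigma\tau}$ is $\pm\mathsf F\circ\theta_\tau^{(p)}\circ\mathsf V$. Since $A$ is ordinary, $\mathsf V$ maps $\omega_{\sigma\tau}$ isomorphically onto $\omega_\tau^{(p)}$. If $\theta_{\sigma\tau}=0$, then $\omega_{\sigma\tau}$ is a subconnection isomorphic to $\omega_\tau^{(p)}$, so the $p$-curvature vanishes on it. Hence $\theta_\tau^{(p)}=0$.
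\end{proof}

\begin{Lemma}\label{lem:phi}
\begin{enumerate}
\item[(1)] For the curve $\Phi_\fp\circ\phi$, the components $\theta_\tau$ with $\tau\mid\fp$ vanish. Each of the other components vanishes if and only if it does for $\phi$.
\item[(2)] We have $d_\fp(\Phi_\fp\circ\phi)=p\,d_\fp(\phi)$, and $d_\fq(\Phi_\fp\circ\phi)=d_\fq(\phi)$ for $\fq\neq\fp$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that the kernel of an $\OO$-linear isogeny is killed by some $a\in\OO$ with $\tau(a)\neq0$ in $k$. Then there is an isogeny in the opposite direction such that both composites are $a$. So the isogeny induces isomorphisms on $H_\tau$ with its connection and filtration, and on the bundles $\omega_\tau$ of the semi-abelian models. We apply this to $A\to\Phi_\fp A$ for $\tau\nmid\fp$, and to $\Phi_\fp A\to A^{(p)}$ for $\tau\mid\fp$. The lemma follows, since $A^{(p)}$ has Kodaira--Spencer map zero and Hodge bundle $\omega^{(p)}$.
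\end{proof}

\begin{Lemma}\label{lem:root}
If $\theta_\tau=0$ for all $\tau\mid\fp$, then $\phi=\Phi_\fp\circ\phi_1$ for an ordinary curve $\phi_1:B\dashrightarrow M(\fc\fp^{-1})_k$.
\end{Lemma}

\begin{proof}
Put $A'=\bigl(\prod_{\fq\neq\fp}\Phi_\fq\bigr)A$. By Lemma~\ref{lem:phi}, its Kodaira--Spencer map is zero. Choose a level $N$ structure on $A'$. The functions on the fine moduli scheme then pull back into the kernel of $d:E\to\Omega_{E/k}$, which is $E^p$. Hence $A'\simeq A_1^{(p)}$ for an HBAV $A_1$ over $E$, whose polarization module is $p\fc\fp^{-1}\simeq\fc\fp^{-1}$. Now
\[
(\Phi_\fp A_1)^{(p)}\simeq\Phi_\fp A'\simeq A^{(p)}.
\]
Homomorphisms of abelian varieties descend along purely inseparable extensions, so $\Phi_\fp A_1\simeq A$. For the same reason $A_1$, like $A'$, is isomorphic to all of its conjugates. Thus it defines the required curve $\phi_1$.
\end{proof}

\begin{Lemma}\label{lem:positive}
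$d_\fp(\phi)>0$ for every $\fp\mid p$.
\end{Lemma}

\begin{proof}
On the semi-abelian model, the maps $\mathsf V:\omega_{\sigma\tau}\to\omega_\tau^{\otimes p}$ are non-zero. Hence $d_\fp(\phi)\leq p\,d_\fp(\phi)$, that is, $d_\fp(\phi)\geq0$.

Suppose that $d_\fp(\phi)=0$. Choose $j>0$ and a totally positive generator of $\fp^j$, so that $\Phi=\Phi_\fp^j$ becomes a self-map of the ordinary locus of $M(\fc)_k$. By Lemma~\ref{lem:phi}, the morphisms $\Phi^i\circ\phi$ $(i\geq0)$ from $B$ to the minimal compactification all have the same degree. They are also defined over a common finite field. Therefore two of them coincide.

Replacing $\phi$ by some $\Phi^i\circ\phi$, we obtain an $\OO$-linear isogeny $\beta:A\to A$ whose kernel is non-trivial and connected. Since $A$ is ordinary, no element of $\OO$ has such a kernel. So $\beta\neq\beta^\dagger$. The elements $\beta+\beta^\dagger$ and $\beta\beta^\dagger$ lie in $\OO$, and $(\beta-\beta^\dagger)^2$ is totally negative by the positivity of the Rosati involution. Thus $\OO[\beta]$ is an order in a CM quadratic extension of $F$, on which $\dagger$ is complex conjugation.

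Almost all closed fibers of the family are ordinary and carry an action of this order. This action and the polarization extend to their canonical lifts. Over $\CC$, there are only finitely many $\fc$-polarized HBAV's with such an action, by the description by ideal classes in the proof of Lemma~\ref{lem:count}. Hence $\phi$ is constant, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
If $\phi$ is degenerate, then $\phi=\Phi_\fp\circ\phi_1$ for some $\fp$, by Lemmas~\ref{lem:pcurv} and~\ref{lem:root}. We repeat this as long as possible. Whenever $\phi=\Phi^{\mathbf a}\circ\phi_0$, Lemmas~\ref{lem:phi} and~\ref{lem:positive} give
\[
d(\phi)\geq d_\fp(\phi)=p^{a_\fp}d_\fp(\phi_0)\geq p^{a_\fp}/|G|.
\]
So the process stops, at a nondegenerate curve, within the stated bound.
\end{proof}

\section{Covering families of rational and elliptic curves}

Let $\delta_0$ and $\mathcal E$ be as in Proposition~\ref{prop:star}.

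\begin{Theorem}\label{thm:main}
Let $k$ be any algebraically closed field whose characteristic $p$ does not divide $D$. If \eqref{eq:star} holds, then $M(\fc)_k$ is not covered by curves of genus at most one, for any $\fc$. This applies in each of the following cases:
\begin{enumerate}
\item[(a)] $D^{1/n}\geq\delta_0$.
\item[(b)] $p\neq2,3$, $F\notin\mathcal E$, and $\Cl^+$ has $2$-rank at most $n/6$.
\item[(c)] $p\neq2,3$, $F\notin\mathcal E$, and the generalized Riemann hypothesis holds.
\end{enumerate}
\end{Theorem}

\begin{proof}
By Proposition~\ref{prop:star}, each of (a)--(c) implies \eqref{eq:star}. By \S\ref{subsec:covered}, we may assume that $k=\CC$ or $k=\overline{\FF}_p$. The condition \eqref{eq:star} does not involve $\fc$, so Theorem~\ref{thm:nondeg} applies to every polarization module.

First, let $k=\CC$. By Theorem~\ref{thm:nondeg}, it suffices to see that every curve is nondegenerate. Suppose that $\theta_\tau=0$, and lift $g$ to a map from the universal covering of its domain to $\HH^n$. The $\tau$-th coordinate of this lift is constant. So $\tau$ embeds the monodromy group in the stabilizer in $SL_2(\RR)$ of a point of $\HH$, which is abelian. By Deligne \cite[Corollaire~4.2.9]{De}, the identity component of the Zariski closure of the monodromy group is semisimple. Hence the monodromy group is finite. A finite covering of the domain of $g$ then maps holomorphically to $\HH^n$. Such a map is constant, which is a contradiction.

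Next, let $k=\overline{\FF}_p$, and suppose that $\mathcal B\to T$ is a covering family. After shrinking $T$, we may assume that $\mathcal B$ maps to the minimal compactification by a morphism, and that every closed fiber gives an ordinary curve. These curves have the same degree $d$. By Theorems~\ref{thm:descent} and~\ref{thm:nondeg}, their images lie in the closure of
\[
\bigcup_{\mathbf a}\Phi^{\mathbf a}\bigl(Y(\fc_{\mathbf a})^{\mathrm{ord}}\bigr).
\]
Here $Y(\fc_{\mathbf a})^{\mathrm{ord}}$ is the ordinary part of $Y(\fc_{\mathbf a})$, and $\mathbf a$ runs over the finitely many families with $p^{a_\fp}\leq|G|\,d$ for all $\fp$. This closure has dimension at most $n-1$, so the family is not dominant.
\end{proof}

\begin{Corollary}
Under the assumptions of Theorem~\ref{thm:main}, no variety admitting a dominant generically finite rational map to $M(\fc)_k$ is uniruled or unirational. In particular, this holds for the Hilbert modular varieties of $F$ of any level invertible in $k$.
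\end{Corollary}

\begin{proof}
A generically finite map does not contract the general member of a covering family of rational curves. The images of these curves would therefore cover $M(\fc)_k$.
\end{proof}

\appendix
\section{Discriminant estimates for totally real fields}\label{app}

We begin with two standard bounds.

\begin{Lemma}\label{lem:L}
Let $1<s\leq2$, and let $K/F$ be a CM quadratic extension with character $\chi$ and relative discriminant $\Delta$. Then
\[
L(1,\chi)\leq(D\Nm\Delta)^{(s-1)/2}L(s,\chi)\qquad\text{and}\qquad2^nh\Reg\leq4\sqrt D\,Z.
\]
\end{Lemma}

\begin{proof}
Consider the entire functions
\begin{gather*}
(D\Nm\Delta)^{s/2}\bigl(\pi^{-(s+1)/2}\Gamma(\tfrac{s+1}2)\bigr)^nL(s,\chi),\\
s(s-1)D^{s/2}\bigl(\pi^{-s/2}\Gamma(\tfrac s2)\bigr)^n\zeta_F(s).
\end{gather*}
By the Hadamard product and the functional equation, the logarithmic derivative of each at a real $s>1$ is $\sum_\rho\operatorname{Re}(s-\rho)^{-1}>0$, where $\rho$ runs over its zeros. So both functions are increasing on $[1,2]$. The second takes the value $2^{n-1}h\Reg$ at $s=1$. It remains to note that $\pi^{-(s-1)/2}\Gamma(\frac{s+1}2)\leq1$ and $\pi^{-s/2}\Gamma(\frac s2)\leq1$ on $[1,2]$.
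\end{proof}

We also use the following three known results on totally real fields.

\begin{enumerate}
\item[(A)] (Zimmert \cite[Satz~3]{Zi}.) For each $\rho<2e^{\gamma_E}=3.56\ldots$, where $\gamma_E$ is Euler's constant, there is $c>0$ such that $\Reg\geq c\rho^n$ for all $F$. We take $\rho=3$.

\item[(B)] (Armitage--Fr\"ohlich \cite{AF}.) The $2$-rank of $\Cl^+$ exceeds that of the class group by at most $n/2$. Hence $\mu\leq2^{n/2}h$.

\item[(C)] (Odlyzko and Serre \cite{Po}, in the form of the basic inequalities of Tsfasman--Vl\u{a}du\c{t} \cite{TV}.) For a prime power $q$, let $N_q$ be the number of primes of $F$ of norm $q$. Consider a sequence of fields with $n\to\infty$, $D^{1/n}\to\delta<\infty$ and $N_q/n\to\psi_q$ for all $q$. Then
\[
\log\delta\geq\log60.8+\sum_q\psi_q\frac{4\log q}{q+1}.
\]
Under the generalized Riemann hypothesis,
\[
\log\delta\geq\log215+\sum_q\psi_q\frac{2\log q}{\sqrt q-1}.
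\]
\end{enumerate}

By (A), (B) and Lemma~\ref{lem:L}, there is an absolute constant $C$ with
\begin{equation}\tag{$**$}\label{eq:mu}
\mu\leq C\,(3\sqrt2)^{-n}\sqrt D\,Z.
\end{equation}

\begin{Proposition}\label{prop:star}
There are a constant $\delta_0$ and a finite set $\mathcal E$ of fields such that \eqref{eq:star} holds for some $s$ in each of the cases \textup{(a)--(c)} of Theorem~\ref{thm:main}.
\end{Proposition}

\begin{proof}
(a) Take $s=5/4$. Since $\zeta_F(5/4)\leq\zeta(5/4)^n\leq5^n$, we have $Z\leq8^nD^{1/8}$. By \eqref{eq:mu}, the right-hand side of \eqref{eq:star} is at most $C_1^nD^{3/4}$ for an absolute constant $C_1$. So any $\delta_0>C_1^4$ will do.

(b) and (c). Here $\epsilon=0$. Suppose that infinitely many fields of the kind considered violate \eqref{eq:star} for every $s$. Their root discriminants are less than $\delta_0$ by (a), so their degrees are unbounded by Hermite's theorem. Passing to a subsequence, we are in the situation of (C), and we may also assume that $n^{-1}\log\mu$ tends to a limit $\kappa\geq0$. Put
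\[
\beta=\sum_q\psi_q\log\frac q{q-1}.
\]
For every $q\geq2$,
\[
\log\frac q{q-1}\leq\frac{4\log q}{q+1}\qquad\text{and}\qquad
4\log\frac q{q-1}\leq\frac{2\log q}{\sqrt q-1}.
\]
Indeed, this is checked directly for $q=2$, and follows from $\log\frac q{q-1}\leq\frac1{q-1}$ for $q\geq3$. Therefore (C) gives $\delta e^{-\beta}\geq60.8$. In case (c), it also gives $\delta e^{-4\beta}\geq215$.

Since $N_q\leq n$, dominated convergence shows that, for a fixed $s$,
\[
\lim\frac{\log Z(s)}n\leq\beta+(s-1)\log(4\sqrt\delta).
\]
We take $n$-th roots in the negation of \eqref{eq:star} and in \eqref{eq:mu}, pass to the limit, and then let $s\to1$. This gives
\[
\delta\leq2\pi^2e\cdot e^{\beta+\kappa}\qquad\text{and}\qquad e^\kappa\leq\frac{\sqrt\delta\,e^\beta}{3\sqrt2}.
\]
In case (b), we have $e^\kappa\leq2^{1/6}$, so
\[
\delta e^{-\beta}\leq2^{1/6}\cdot2\pi^2e<60.3.
\]
In case (c), the two inequalities combine to give
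\[
\delta e^{-4\beta}\leq\Bigl(\frac{2\pi^2e}{3\sqrt2}\Bigr)^2<160.
\]
Both contradict the lower bounds above.
\end{proof}

\end{document}
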